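\documentclass[11pt]{article}
\usepackage[top=1in,bottom=1in,left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\proof}{\noindent\textbf{Proof.\ }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The multiplicative complexity of polynomial multiplication over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
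\maketitle

\begin{abstract}
We show that multiplying two polynomials of degree less than $n$ over a fixed finite field $\F_q$ requires $4n-o(n)$ nonscalar operations, even if divisions are allowed. The previous lower bounds had leading constant $3.52$ for $q=2$ and less than $3.02$ for $q\ge 3$. The constant $4$ is the largest one that is valid for all finite fields. The proof restricts an algorithm to a space of Hankel matrices and finds the ranks of the skew-symmetrized unfoldings of this space. It also shows that the tensor rank of polynomial multiplication is exactly $3n-2-\lfloor q/2\rfloor$ for $q/2+1<n\le (q^2+3)/2$. This formula was known for $n\le q+2$.
\end{abstract}

\section{Introduction}

Let $\F$ be a field and let $P_j$ be the space of forms of degree $j$ in $x,y$ over $\F$. (For $j<0$ we set $P_j=0$.) The substitution $y=1$ identifies $P_{n-1}$ with the polynomials of degree less than $n$. We regard the coefficients of $a,b\in P_{n-1}$ as $2n$ indeterminates. A \emph{quadratic algorithm} of length $r$ for the product $ab$ is a polynomial identity
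\begin{equation}\label{alg}
ab=\sum_{i=1}^r \pi_i(a,b)\,w_i,\qquad w_1,\ldots,w_r\in P_{2n-2},
\end{equation}
where each $\pi_i$ is a product of two linear forms in the $2n$ indeterminates. For $\F=\F_q$ denote the minimal length by $M_q(n)$. This is also the minimal number of nonscalar multiplications in a straight-line program without divisions \cite[Chapter 14]{BCS97}. If each $\pi_i$ has to be a linear form in $a$ times a linear form in $b$, the minimal length is the rank of the multiplication tensor, denoted by $R_q(n)$. Let $L_q(n)$ be the minimal number of nonscalar multiplications and divisions in a straight-line program over $\F_q$; see \S\ref{S:div}. Thus
\[2n-1\le L_q(n)\le M_q(n)\le R_q(n).\]

For $n\le q/2+1$, interpolation at $2n-1$ points of the projective line gives $R_q(n)=2n-1$. For larger $n$ there are too few points. The complexity in this case has been studied since the work of Winograd \cite{Win77}, who used the Chinese remainder theorem with moduli of higher degree. Brown and Dobkin \cite{BD80} deduced from bounds for binary codes that $R_2(n)\ge 3.52n$ for large $n$. Kaminski and Bshouty \cite{KB89} proved the lower bound $3n-o(n)$ for every $q$, and they found the exact value $3n-2-\lfloor q/2\rfloor$ for $q/2+1<n\le q+2$. Kaminski \cite{Kam05} then showed that
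\[M_q(n)\ge \Big(3+\frac{(q-1)^2}{q^5+(q-1)^3}\Big)n-o(n),\]
and Bshouty and Kaminski \cite{BK06} showed that $L_q(n)\ge 3n-o(n)$. These are the best asymptotic lower bounds that we know of. Wang \cite{Wan26} recently improved several bounds for small $n$ by a computer search.

The best asymptotic upper bounds come from interpolation on algebraic curves, introduced by D.~V.~and G.~V.~Chudnovsky \cite{CC88}. For a square $q\ge 9$ the results of \cite{STV92,Ran12} give
\begin{equation}\label{chud}
R_q(n)\le 4\Big(1+\frac{1}{\sqrt q-2}\Big)n+o(n).
\end{equation}
So as $q$ grows, the leading constant tends to $3$ in the lower bounds and to $4$ in the upper bounds. Our purpose is to close this gap. The main theorem is the following.

\begin{theo}\label{maintheo}
Let $q$ be a prime power and $n,d\in\N$. Then
\begin{equation}\label{mainineq}
M_q(n)\ge \Big(4-\frac2d\Big)n-\Big(\frac d2+6\Big)q^{d-1}.
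\end{equation}
In particular, if $\ell=\log_q n\ge 2$, then
\begin{equation}\label{mainasym}
M_q(n)\ge 4n-\frac{2n}{\ell}-O\Big(\frac{n\log \ell}{\ell^2}\Big).
\end{equation}
\end{theo}

All implied constants in this paper are absolute. By \eqref{chud}, no constant larger than $4$ is valid for all $q$. The term $2n/\ell$ is also sharp in the range $\ell\le q/2-1$. For $d=2$ the argument can be made exact.

\begin{theo}\label{exacttheo}
If $n>q/2+1$, then $M_q(n)\ge 3n-2-\lfloor q/2\rfloor$. If in addition $n\le (q^2+3)/2$, then
\[M_q(n)=R_q(n)=3n-2-\lfloor q/2\rfloor.\]
\end{theo}

For example $R_3(6)=15$, where \cite{Wan26} gives $14\le R_3(6)\le 15$. The lower bound $4n-o(n)$ persists when divisions are allowed.

\begin{theo}\label{divtheo}
If $\ell=\log_q n\ge 2$, then $L_q(n)\ge 4n-O(n\ell^{-1/4})$.
\end{theo}

Our argument has some resemblance to Friedland's work on Comon's conjecture \cite{Fri16}. To study a decomposition that is longer than the rank of an unfolding, he picks a basis among the factors in one mode, compares coefficients in this basis, and uses skew-symmetrization to constrain the other factors. For \eqref{alg}, we pick a basis among the $w_i$ and keep the coefficients of only $o(n)$ basis vectors. This eliminates $2n-o(n)$ products. The remaining products compute a space $H$ of Hankel matrices, and a skew-symmetrized unfolding of $H$ shows that there are at least $2n-o(n)$ of them.

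In \cite{Fri16} the length exceeds the rank of the unfolding by at most one, and the second exterior power is enough. Here the excess is linear in $n$, so we need high exterior powers. These give the Koszul flattenings of Landsberg and Ottaviani \cite{LO15}, which extend Strassen's commutator bound \cite{Str83}. Bl\"aser \cite{Bla99} and Landsberg \cite{Lan14} combined bounds of this kind with the elimination of products, in the case of matrix multiplication. Koszul flattenings of Hankel tensors were studied by Nie and Ye \cite{NY19}, and by Li \cite{Li26}, who uses a vector bundle on $\PP^1$ for this purpose. The idea of exploiting the scarcity of short linear recurrences over $\F_q$ by means of Hankel matrices is due to Kaminski and Bshouty \cite{KB89}. What we add is a rank formula for an arbitrary space of Hankel matrices (Theorem \ref{rankformula}) and a choice of $H$ that makes this rank nearly maximal (Lemma \ref{choice}).

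The paper is arranged as follows. In \S\ref{S:kos} we recall the elimination of products and the Koszul bound. In \S\ref{S:hank} we prove the rank formula, and in \S\ref{S:choice} we choose $H$. These three sections are valid over any field. Theorems \ref{maintheo}, \ref{exacttheo} and \ref{divtheo} are proved in \S\ref{S:fin}, \S\ref{S:two} and \S\ref{S:div} respectively. In \S\ref{S:sharp} we compare our results with the upper bounds, and in \S\ref{S:open} we state what remains open.

\section{Koszul flattenings}\label{S:kos}

Write $[s]=\{1,\ldots,s\}$ and $z^+=\max(z,0)$. Each $h\in P_{2n-2}^*$ gives a quadratic form $h(ab)$ in the $2n$ indeterminates. As a bilinear form in $a$ and $b$, it is represented by an $n\times n$ Hankel matrix. For $u\in P_j$ define $h\cdot u\in P_{2n-2-j}^*$ by $(h\cdot u)(v)=h(uv)$.

Let $H\subseteq P_{2n-2}^*$ be a subspace. Denote by $M(H)$ the minimal number of products of two linear forms whose span contains $h(ab)$ for all $h\in H$.

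The products $ab$ span $P_{2n-2}$. Hence so do the vectors $w_i$ in \eqref{alg}. Choose a basis of $P_{2n-2}$ among them. We call the dual basis $h_1,\ldots,h_{2n-1}$ of $P_{2n-2}^*$ a \emph{dual basis of the algorithm}.

\begin{lemma}\label{subst}
Assume that \eqref{alg} holds and that $H$ is spanned by $c$ elements of a dual basis of the algorithm. Then $r\ge 2n-1-c+M(H)$.
\end{lemma}
\proof For $h\in H$ we have $h(ab)=\sum_i h(w_i)\pi_i$. There are $2n-1-c$ basis vectors $w_i$ on which every $h\in H$ vanishes. The corresponding products can be omitted.\qed

Let $\dim H=c$ and $p\in[c]$. The $p$-th Koszul flattening of $H$ is the map
\begin{gather}
\kappa_p:\textstyle\bigwedge^pH\otimes P_{n-1}\to\bigwedge^{p-1}H\otimes P_{n-1}^*,\notag\\
(h_1\wedge\cdots\wedge h_p)\otimes a\mapsto\sum_{i=1}^p(-1)^{i-1}(h_1\wedge\cdots\wedge\widehat{h_i}\wedge\cdots\wedge h_p)\otimes (h_i\cdot a),\label{kappa}
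\end{gather}
where $h_1,\ldots,h_p$ are arbitrary elements of $H$. For $p=1$ it is an ordinary unfolding. The next lemma is the bound of \cite{LO15}. We include a proof, since we need it for quadratic algorithms and in every characteristic.

\begin{lemma}\label{koszul}
$\rank\kappa_p\le \binom{c-1}{p-1}M(H)$.
\end{lemma}
\proof Let $V=P_{n-1}\oplus P_{n-1}$. A quadratic form $\phi$ on $V$ has the polarization $V\to V^*$ given by the bilinear form $\phi(v+v')-\phi(v)-\phi(v')$. The polarization of a product of two linear forms has rank at most $2$. The polarization of $h(ab)$ is $(a,b)\mapsto(h\cdot b,h\cdot a)$.

To any linear map $\Phi:H\to\mathrm{Hom}(V,V^*)$ associate the map $K(\Phi):\bigwedge^pH\otimes V\to\bigwedge^{p-1}H\otimes V^*$ defined as in \eqref{kappa}, with $\Phi(h_i)v$ in place of $h_i\cdot a$. It depends linearly on $\Phi$. Let $\Phi(h)$ be the polarization of $h(ab)$. Then $K(\Phi)$ is a direct sum of two copies of $\kappa_p$.

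On the other hand, $\Phi$ is a sum of $M(H)$ maps $h\mapsto\omega(h)B$ with $\omega\in H^*$ and $\rank B\le 2$. For such a map, $K$ is the tensor product of $B$ and the contraction with $\omega$. The contraction has rank at most $\binom{c-1}{p-1}$. Hence $2\rank\kappa_p\le 2\binom{c-1}{p-1}M(H)$.\qed

\section{Spaces of Hankel matrices}\label{S:hank}

We use two standard facts about the projective line over $\F$. First, every vector bundle is a direct sum of line bundles $\cO(j)$, whose degrees are unique up to order. This is Grothendieck's theorem; see \cite{HM82} for an arbitrary field. Second, $\rH^0(\cO(j))=P_j$ and $\rH^1(\cO(-j-2))=P_j^*$ for all $j\in\Z$. Under this identification, multiplication by a form $u$ acts on $\rH^1$ as $h\mapsto h\cdot u$.

Let $H\subseteq P_{2n-2}^*=\rH^1(\cO(-2n))$ have dimension $c$, and put $s=c+1$. Since
\[\mathrm{Ext}^1(H\otimes\cO,\cO(-2n))=\mathrm{Hom}(H,\rH^1(\cO(-2n))),\]
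there is an extension
\begin{equation}\label{ext}
0\to\cO(-2n)\to\cG\to H\otimes\cO\to0
\end{equation}
whose connecting map is the inclusion of $H$. The bundle $\cG$ has rank $s$ and degree $-2n$. Thus
\begin{equation}\label{type}
\cG\cong\bigoplus_{i=1}^s\cO(-e_i),\qquad \sum_{i=1}^se_i=2n.
\end{equation}
We call $(e_1,\ldots,e_s)$ the \emph{type} of $H$. For $I\subseteq[s]$ let $e_I=\sum_{i\in I}e_i$. For example, $H=0$ has type $(2n)$, and $H=P_{2n-2}^*$ has type $(1,\ldots,1)$.

\begin{lemma}\label{typelem}
For $k\in[2n]$ consider the map
\[A_k(H):H\otimes P_{k-1}\to P_{2n-1-k}^*,\qquad h\otimes u\mapsto h\cdot u.\]
\begin{enumerate}
\item $A_k(H)$ is injective if and only if $e_i\ge k$ for all $i$.
\item $A_k(H)$ is surjective if and only if $e_i\le k$ for all $i$.
\end{enumerate}
\end{lemma}
\proof Twist \eqref{ext} by $\cO(k-1)$. The connecting map becomes $A_k(H)$. We have $\rH^0(\cO(k-1-2n))=0$ and $\rH^1(\cO(k-1))=0$. Hence its kernel is $\rH^0(\cG(k-1))$ and its cokernel is $\rH^1(\cG(k-1))$. By \eqref{type}, their dimensions are $\sum_i(k-e_i)^+$ and $\sum_i(e_i-k)^+$.\qed

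The type also determines the ranks of all the Koszul flattenings.

\begin{theo}\label{rankformula}
For $p\in[c]$ one has
\[\rank\kappa_p=n\binom cp-\sum_{I\subseteq[s],\,|I|=p}(n-e_I)^+.\]
Consequently
\begin{equation}\label{MHbound}
M(H)\ge\frac{nc}{p}-\binom{c-1}{p-1}^{-1}\sum_{|I|=p}(n-e_I)^+.
\end{equation}
\end{theo}
\proof The subbundle in \eqref{ext} has rank one. So the $p$-th exterior power, twisted by $\cO(n-1)$, gives an exact sequence
\[\textstyle 0\to\bigwedge^{p-1}H\otimes\cO(-n-1)\to(\bigwedge^p\cG)(n-1)\to\bigwedge^pH\otimes\cO(n-1)\to0.\]
We claim that its connecting map is $\kappa_p$. Choose splittings $\sigma_0,\sigma_1$ of \eqref{ext} over the two standard affine charts. For $h\in H$ the difference $\zeta(h)=\sigma_1(h)-\sigma_0(h)$ is a \v Cech cocycle of $\cO(-2n)$ which represents $h$. As $\zeta(h)\wedge\zeta(h')=0$, we obtain
\[\bigwedge_{j=1}^p\sigma_1(h_j)-\bigwedge_{j=1}^p\sigma_0(h_j)=\sum_{i=1}^p(-1)^{i-1}\zeta(h_i)\wedge\bigwedge_{j\ne i}\sigma_0(h_j).\]
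Multiply this equality by $a\in P_{n-1}$. The cocycle $a\zeta(h_i)$ represents $h_i\cdot a$, so we get \eqref{kappa}. This proves the claim.

Since $\rH^0(\cO(-n-1))=0$, it follows that
\[\ker\kappa_p\cong\rH^0\big(({\textstyle\bigwedge^p}\cG)(n-1)\big)=\bigoplus_{|I|=p}\rH^0(\cO(n-1-e_I)).\]
This gives the rank. Lemma \ref{koszul} and the identity $\binom cp=\frac cp\binom{c-1}{p-1}$ give \eqref{MHbound}.\qed

\begin{corol}\label{variance}
Let $\bar e=2n/s$ and $\Delta=\sum_{i=1}^s(e_i-\bar e)^2$. Then
\[M(H)\ge 2n-2\bar e-\sqrt\Delta.\]
\end{corol}
\proof For $s=1$ the right-hand side is negative. Let $s\ge2$ and $p=\lceil s/2\rceil\in[c]$. Then
\[\frac{nc}p\ge 2n\,\frac{s-1}{s+1}\ge 2n-2\bar e.\]
Put
\[\gamma=\binom{c-1}{p-1}\Big/\binom sp=\frac{p(s-p)}{s(s-1)}\ge\frac14.\]
Let $I$ be a uniformly random $p$-subset of $[s]$. Then $e_I$ has mean $p\bar e\ge n$ and variance $\gamma\Delta$. Hence
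\[\E(n-e_I)^+\le\E(p\bar e-e_I)^+=\tfrac12\,\E|e_I-p\bar e|\le\tfrac12\sqrt{\gamma\Delta}.\]
The term subtracted in \eqref{MHbound} equals $\gamma^{-1}\E(n-e_I)^+$, so it is at most $\sqrt\Delta$.\qed

\section{The choice of $H$}\label{S:choice}

In view of Lemma \ref{subst} and Corollary \ref{variance}, we need a space $H$ for which both $\dim H$ and $\max_i e_i$ are small. The following property of a dual basis provides one.

\begin{defn}\label{defsep}
Let $d\ge1$ and $Q\ge0$ be integers. A basis $h_1,\ldots,h_{2n-1}$ of $P_{2n-2}^*$ is called $(d,Q)$-separating if for each nonzero $f\in P_{2n-1-d-Q}$ there is an index $j$ such that
\begin{equation}\label{sep}
h_j(fuP_Q)\ne0\quad\text{for every nonzero }u\in P_{d-1}.
\end{equation}
\end{defn}

\begin{lemma}\label{choice}
Let $d\le 2n$. Every $(d,Q)$-separating basis has a subset whose span $H$ has a type satisfying $d\le e_i\le d+Q$ for all $i$.
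\end{lemma}
\proof Take a maximal subset of the basis such that $A_d(H)$ is injective for its span $H$. (The empty set has this property.) By Lemma \ref{typelem}, $e_i\ge d$ for all $i$. In particular $e_i\le 2n$, by \eqref{type}.

Suppose that some $e_i$ exceeds $d+Q$. Then $d+Q<2n$, and $A_{d+Q}(H)$ is not surjective. So there is a nonzero $f\in P_{2n-1-d-Q}$ with
\begin{equation}\label{killed}
h(fP_{d+Q-1})=0\quad\text{for all }h\in H.
\end{equation}
Choose $h_j$ as in \eqref{sep}. Then $h_j\notin H$. Let $H'=H\oplus\F h_j$, and let $\theta+h_j\otimes u$ lie in the kernel of $A_d(H')$, where $\theta\in H\otimes P_{d-1}$. By \eqref{killed}, the functional $A_d(H)\theta$ vanishes on $fP_Q$. Hence $h_j(fuP_Q)=0$, and \eqref{sep} gives $u=0$. As $A_d(H)$ is injective, $\theta=0$. Thus $A_d(H')$ is injective, contrary to maximality.\qed

\begin{theo}\label{general}
Assume that a quadratic algorithm of length $r$ over a field $\F$ has a $(d,Q)$-separating dual basis. Then
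\[r\ge\Big(4-\frac2d\Big)n-\frac{dQ}4-2(d+Q).\]
\end{theo}
\proof For $d>2n$ the right-hand side is negative. Otherwise take $H$ from Lemma \ref{choice}, and let $X=\sum_i(e_i-d)=2n-ds\ge0$. Then
\[\bar e\le d+Q,\qquad \Delta\le\sum_i(e_i-d)^2\le QX.\]
Lemma \ref{subst} and Corollary \ref{variance} give
\[r\ge 4n-s-2\bar e-\sqrt\Delta\ge\Big(4-\frac2d\Big)n+\frac Xd-\sqrt{QX}-2(d+Q).\]
Finally, $\sqrt{QX}\le X/d+dQ/4$.\qed

\section{The case $\F=\F_q$}\label{S:fin}

For $d\in\N$ put
\begin{equation}\label{Lambda}
\Lambda_d=\prod_{i=1}^{d-1}\big(x^{q^i}y-xy^{q^i}\big),\qquad Q_d=\sum_{i=1}^{d-1}q^i.
\end{equation}
Then $Q_d\le 2q^{d-1}$ and $\deg\Lambda_d=Q_d+d-1\le 3q^{d-1}$.

\begin{lemma}\label{finsep}
Let $\F=\F_q$ and $d\in\N$.
\begin{enumerate}
\item Every nonzero $u\in P_{d-1}$ divides $\Lambda_d$.
\item Every basis of $P_{2n-2}^*$ is $(d,Q_d)$-separating.
\end{enumerate}
\end{lemma}
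\proof \emph{1.} An irreducible form of degree $k$ divides $x^{q^i}y-xy^{q^i}$ whenever $k$ divides $i$. So its multiplicity in $\Lambda_d$ is at least $\lfloor(d-1)/k\rfloor$. Its multiplicity in $u$ is at most this number.

\noindent\emph{2.} Let $f\in P_{2n-1-d-Q_d}$ be nonzero. Then $f\Lambda_d$ is a nonzero element of $P_{2n-2}$, so $h_j(f\Lambda_d)\ne0$ for some $j$. By part \emph{1}, $f\Lambda_d\in fuP_{Q_d}$ for every nonzero $u\in P_{d-1}$.\qed

\noindent\textbf{Proof of Theorem \ref{maintheo}.} Apply Theorem \ref{general} with $Q=Q_d$. Since $d\le q^{d-1}$, we have $dQ_d/4+2(d+Q_d)\le(d/2+6)q^{d-1}$. This proves \eqref{mainineq}.

For \eqref{mainasym} we may assume that $\ell$ is large. Take $d=\lfloor\ell-3\log_2\ell\rfloor+1$. Then $q^{d-1}\le n/\ell^3$ and $2/d=2/\ell+O(\ell^{-2}\log\ell)$. Now use \eqref{mainineq}.\qed

\begin{corol}
Let $B$ be a nonzero finitely generated commutative ring, for instance $\Z$ or $\Z[1/k]$. A quadratic algorithm \eqref{alg} with coefficients in $B$ has length at least $4n-o(n)$.
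\end{corol}
\proof The quotient of $B$ by a maximal ideal is a finite field. Reduce \eqref{alg} modulo this ideal and apply Theorem \ref{maintheo}.\qed

\section{The case $d=2$}\label{S:two}

In this section we prove Theorem \ref{exacttheo}. For this we replace the variance estimate of Corollary \ref{variance} by a convexity argument.

\begin{lemma}\label{convex}
Let $q\ge2$ be an integer. Assume that $c=\dim H\ge1$ and that the type of $H$ satisfies $2\le e_i\le q+2$ for all $i$. Then
\[M(H)\ge n+c-1-\lfloor q/2\rfloor.\]
\end{lemma}
\proof Let $t_i=e_i-2\in[0,q]$ and $m=n-s$. Then $\sum_it_i=2m$, so $m\ge0$. We have to show that
\begin{equation}\label{goal}
M(H)\ge 2c+m-\lfloor q/2\rfloor.
\end{equation}
Put $p=\lceil s/2\rceil\in[c]$ and $z=n-2p\in\{m,m-1\}$. The sum in \eqref{MHbound} equals
\[\Psi(t)=\sum_{|I|=p}\Big(z-\sum_{i\in I}t_i\Big)^+.\]

Suppose first that $z<0$. Then $m=0$, $s=n$ is odd and $\Psi(t)=0$. By \eqref{MHbound},
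\[M(H)\ge\frac{2n(n-1)}{n+1}>2n-4=2c-2.\]
Hence $M(H)\ge2c-1$, which implies \eqref{goal}.

Suppose now that $z\ge0$, and let $g=(m-\lfloor q/2\rfloor)^+$. Then
\[g\le z\le m\le 2m-g.\]
We claim that $t_i\le 2m-g$ for all $i$. This is clear for $g=0$. For $g>0$ we have $2m-g=m+\lfloor q/2\rfloor\ge2\lfloor q/2\rfloor+1\ge q$. So $t$ lies in the polytope
\[\Big\{\tau\in[0,2m-g]^s:\ \sum_i\tau_i=2m\Big\}.\]
A vertex of this polytope has at most one coordinate strictly between $0$ and $2m-g$. Hence the vertices are the permutations of $(2m-g,g,0,\ldots,0)$. The function $\Psi$ is convex and symmetric, so
\begin{align*}
\Psi(t)\le\Psi(2m-g,g,0,\ldots,0)&=z\binom{c-1}{p}+(z-g)\binom{c-1}{p-1}\\
&=z\binom cp-g\binom{c-1}{p-1}.
\end{align*}
Now \eqref{MHbound} gives $M(H)\ge(n-z)c/p+g=2c+g$, and \eqref{goal} follows.\qed

\noindent\textbf{Proof of Theorem \ref{exacttheo}.} Consider a quadratic algorithm of length $r$ over $\F_q$, and take a dual basis of it. By Lemma \ref{finsep} this basis is $(2,q)$-separating. Lemma \ref{choice} gives a space $H$ with $2\le e_i\le q+2$. As $2n>q+2$, the type of $H$ is not $(2n)$, so $c\ge1$. Lemmas \ref{subst} and \ref{convex} give
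\[r\ge(2n-1-c)+(n+c-1-\lfloor q/2\rfloor)=3n-2-\lfloor q/2\rfloor.\]

The upper bound is the Chinese remainder algorithm of \cite{Win77}. The form $ab$ is determined linearly by its restriction to any effective divisor of degree $2n-1$ on $\PP^1$. A simple rational point costs one bilinear multiplication. A point of degree two, or a double rational point, costs three by Karatsuba's formula.

Let $j=n-1-\lceil q/2\rceil$. The assumptions on $n$ give $0\le j\le(q^2-q)/2$, and $(q^2-q)/2$ is the number of points of degree two. Take $j$ such points and all $q+1$ rational points. If $q$ is odd, double one rational point. The divisor has degree $2n-1$. The cost is $q+1+3j$ for even $q$ and $q+3+3j$ for odd $q$. In both cases it equals $3n-2-\lfloor q/2\rfloor$.\qed

\section{The case of programs with divisions}\label{S:div}

Let $X$ denote the $2n$ coefficients of $a$ and $b$. A \emph{straight-line program} of length $r$ over $\F_q$ is a sequence $g_1,\ldots,g_r\in\F_q(X)$ in which each $g_i$ is a product or a quotient of two elements of the $\F_q$-span of $1,X,g_1,\ldots,g_{i-1}$. It computes $ab$ if every coefficient of $ab$ lies in the $\F_q$-span of $1,X,g_1,\ldots,g_r$. The minimal length of such a program is $L_q(n)$.

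We remove the divisions by Strassen's Taylor expansion \cite{Str73}. This enlarges the field, so Lemma \ref{finsep} no longer gives a separating basis. However, a complete flag remains defined over $\F_q$, and we show that this is enough. In this section $\F=\F_q(\xi)$, where $\xi$ consists of $2n$ new indeterminates. A subspace of $P_j$ is called \emph{rational} if it is spanned by forms with coefficients in $\F_q$.

\begin{lemma}\label{taylor}
There is a quadratic algorithm of length $L_q(n)$ over $\F$ with a dual basis $h_1,\ldots,h_{2n-1}$ such that all the subspaces
\begin{equation}\label{flag}
F_0=P_{2n-2},\qquad F_j=\ker h_1\cap\cdots\cap\ker h_j,\quad j\in[2n-1],
\end{equation}
are rational.
\end{lemma}
\proof Let $g_1,\ldots,g_r$ be a program of minimal length. The substitution $X=\xi+Z$ embeds $\F_q(X)$ in $\F[[Z]]$. Denote by $g^{(k)}$ the homogeneous part of degree $k$ of the image of $g$. Note that $g^{(0)}=g(\xi)\ne0$ if $g\ne0$. We have
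\begin{align*}
g^{(2)}&=u^{(1)}v^{(1)}+u^{(0)}v^{(2)}+v^{(0)}u^{(2)}&&\text{if }g=uv,\\
v^{(0)}g^{(2)}&=-g^{(1)}v^{(1)}+u^{(2)}-g^{(0)}v^{(2)}&&\text{if }g=u/v.
\end{align*}
By induction there are products $\pi_1,\ldots,\pi_r$ of two linear forms in $Z$ such that $g_i^{(2)}=\pi_i+\sum_{j<i}\nu_{ij}\pi_j$ with $\nu_{ij}\in\F$.

Up to affine terms in $X$, the product $ab$ equals $\sum_ig_i\lambda_i$, where the forms $\lambda_i\in P_{2n-2}$ have coefficients in $\F_q$. Taking parts of degree two gives \eqref{alg}, in the variables $Z$, with
\[w_j=\lambda_j+\sum_{i>j}\nu_{ij}\lambda_i.\]
Hence $\spn(w_j,\ldots,w_r)=\spn(\lambda_j,\ldots,\lambda_r)$ is rational for every $j$. Take the basis formed by those $w_j$ that do not lie in $\spn(w_{j+1},\ldots,w_r)$, in their given order. For its dual basis, each nonzero space in \eqref{flag} is one of these spans.\qed

\begin{lemma}\label{flagsep}
Assume that the subspaces \eqref{flag} are rational. Let $d,k\in\N$ and
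\[Q=\lceil 2d^2n/k\rceil+3dq^{k-1}+k.\]
Then the basis $h_1,\ldots,h_{2n-1}$ is $(d,Q)$-separating.
\end{lemma}
\proof Suppose that for some nonzero $f\in P_{2n-1-d-Q}$ the condition \eqref{sep} fails for every $j$. In particular $k\le Q<2n-1$.

We first look at the flag alone. The spaces
\[W_j=\{w\in P_{2n-1-k}:\ wP_{k-1}\subseteq F_j\}\]
are rational and form a decreasing chain. Multiplication gives a pairing
\[W_{j-1}\times P_{k-1}\to F_{j-1}/F_j\]
with values in a line. It is defined over $\F_q$, and its left kernel is $W_j$. So its rank is $\dim W_{j-1}-\dim W_j\le k$. Call $j$ \emph{exceptional} if this rank is $k$. There are at most $2n/k$ exceptional indices. For any other $j$ the right kernel is nonzero and rational. Hence there is a nonzero $v_j\in P_{k-1}$, with coefficients in $\F_q$, such that
\begin{equation}\label{vj}
h_j(v_jW_{j-1})=0.
\end{equation}
By Lemma \ref{finsep}, $v_j$ divides $\Lambda_k$.

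Let $D=d+Q-1$. Say that a nonzero form $u$ of degree at most $D$ \emph{kills} $j$ if $h_j(fuP_{D-\deg u})=0$. Recall that two coprime binary forms of degrees $\alpha$ and $\beta$ generate all forms of degree at least $\alpha+\beta-1$. Therefore, if $u$ and $u'$ kill $j$ and $\deg u+\deg u'\le D$, then $\gcd(u,u')$ kills $j$. Let $u_j$ be a form of minimal degree that kills $j$. By our assumption on $f$ we have $\deg u_j\le d-1$. Minimality now shows that
\begin{equation}\label{divides}
u_j\text{ divides every form of degree at most }Q\text{ that kills }j.
\end{equation}

Put
\[U_0=1,\qquad U_j=\lcm(u_1,\ldots,u_j),\qquad \Theta=\Lambda_k\prod_{j\text{ exceptional}}u_j.\]
Then $\deg\Theta^d\le d(3q^{k-1}+2dn/k)\le Q-k$. We prove by induction that $U_j$ divides $\Theta^d$. Assume this for $U_{j-1}$. Since $\deg u_j<d$, it suffices to show that every irreducible factor of $u_j$ divides $\Theta$. This is clear if $j$ is exceptional. Otherwise, note that $U_{j-1}$ kills $1,\ldots,j-1$. Hence
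\[fU_{j-1}P_{D-\deg U_{j-1}-(k-1)}\subseteq W_{j-1}.\]
By \eqref{vj}, the form $v_jU_{j-1}$ kills $j$. Its degree is less than $Q$, so $u_j$ divides it by \eqref{divides}. All irreducible factors of $v_j$ and of $U_{j-1}$ divide $\Theta$. This completes the induction.

Thus $\Theta^d$ kills every $j$. So the nonzero space $f\Theta^dP_{D-\deg\Theta^d}$ is annihilated by a basis of $P_{2n-2}^*$, which is impossible.\qed

\noindent\textbf{Proof of Theorem \ref{divtheo}.} Let $k=\lceil\ell/2\rceil$ and $d=\lceil\ell^{1/4}\rceil$, and take $Q$ from Lemma \ref{flagsep}. We have $q^{k-1}\le\sqrt n$ and $\ell\le\log_2n$. Hence
\[dQ=O(d^3n/k+d^2\sqrt n+dk)=O(n\ell^{-1/4}).\]
By Lemmas \ref{taylor} and \ref{flagsep}, Theorem \ref{general} applies over $\F_q(\xi)$ with $r=L_q(n)$. It gives $L_q(n)\ge4n-2n/d-O(dQ)=4n-O(n\ell^{-1/4})$.\qed

\section{Sharpness of the bounds}\label{S:sharp}

Let $\mu_q(k)$ be the rank of the multiplication in $\F_{q^k}$ over $\F_q$. Let $A(q)$ be Ihara's constant, that is, the upper limit of the ratio of the number of rational points to the genus, over curves over $\F_q$ whose genus tends to infinity. We use the following published results:
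\begin{enumerate}
\item[(a)] $\limsup_k\mu_q(k)/k\le2\big(1+\frac1{\sqrt q-2}\big)$ if $q\ge9$ is a square \cite{Ran12};
\item[(b)] $\liminf_k\mu_q(k)/k\le2\big(1+\frac1{A(q)-1}\big)$ if $A(q)>1$ \cite{Ran12};
\item[(c)] $A(q)\ge c_0\log q$ for an absolute constant $c_0>0$ \cite{Ser83}.
\end{enumerate}
The bounds (a) and (b) were first stated in \cite{STV92}.

\begin{theo}\label{sharp}
The following statements hold.
\begin{enumerate}
\item If $q\ge9$ is a square, then
\[4\le\liminf_{n\to\infty}\frac{L_q(n)}n\le\limsup_{n\to\infty}\frac{R_q(n)}n\le4+\frac4{\sqrt q-2}.\]
\item The lower limits of $L_q(n)/n$, $M_q(n)/n$ and $R_q(n)/n$ as $n\to\infty$ are at least $4$. They tend to $4$ as $q\to\infty$ through all prime powers.
\item If $d\le q/2+1$ and $2n-1\le q^d$, then
\[\Big(4-\frac2d\Big)n-\Big(\frac d2+6\Big)q^{d-1}\le M_q(n)\le R_q(n)\le\Big(4-\frac2d\Big)n.\]
\item If $\ell=\log_qn$ satisfies $2\le\ell\le q/2-1$, then both $M_q(n)$ and $R_q(n)$ equal $4n-2n/\ell+O(n\ell^{-2}\log\ell)$.
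\end{enumerate}
\end{theo}
\proof The lower bounds are Theorems \ref{maintheo} and \ref{divtheo}.

\noindent\emph{1, 2.} If $k\ge2n-1$, the product of two polynomials of degree less than $n$ is unchanged by reduction modulo an irreducible polynomial of degree $k$. Hence $R_q(n)\le\mu_q(k)$. For part \emph{1} use (a) with $k=2n-1$. For part \emph{2} use (b) and (c) with $n=\lceil k/2\rceil$.

\noindent\emph{3.} We again use the algorithm of \cite{Win77}. The irreducible factors of $x^{q^d}-x$ are distinct and have degree at most $d$. Exactly $q\ge d-1$ of them are linear. Choose nonlinear factors as long as one can be added without the total degree exceeding $2n-1$. The missing degree is at most $q$, and we fill it with linear factors. A product modulo a factor of degree $k\le d$ takes $2k-1\le(2-1/d)k$ multiplications by interpolation, since $2k-1\le q+1$. Hence $R_q(n)\le(2-1/d)(2n-1)$.

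\noindent\emph{4.} Apply part \emph{3} with $d=\lceil\ell\rceil+1$. It gives $R_q(n)\le4n-2n/(\ell+2)$.\qed

\section{Two remaining problems}\label{S:open}

The first problem is to find the leading constant for a fixed $q$. Theorem \ref{sharp} determines it only in the limit $q\to\infty$. We do not know whether $\liminf_nR_q(n)/n>4$ for some $q$. Lemmas \ref{subst} and \ref{koszul} cannot show this, since $\rank\kappa_p\le n\min\big(\binom cp,\binom c{p-1}\big)<2n\binom{c-1}{p-1}$.

The second problem concerns the Chinese remainder algorithm. Fix $d$ and let $q\to\infty$. By part \emph{3} of Theorem \ref{sharp}, this algorithm is asymptotically optimal when $q^{d-1}=o(n)$ and $n\le q^d/2$. For $d=2$, Theorem \ref{exacttheo} removes the first assumption and gives the exact value. For $d\ge3$ and $n$ of order $q^{d-1}$, our lower and upper bounds can still differ in the leading constant.

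\begin{thebibliography}{99}

\bibitem{Bla99} M. Bl\"aser, A $\frac52n^2$-lower bound for the rank of $n\times n$-matrix multiplication over arbitrary fields, \emph{Proc. 40th IEEE FOCS} (1999), 45--50.

\bibitem{BD80} M. R. Brown and D. P. Dobkin, An improved lower bound on polynomial multiplication, \emph{IEEE Trans. Comput.} 29 (1980), 337--340.

\bibitem{BK06} N. H. Bshouty and M. Kaminski, Polynomial multiplication over finite fields: from quadratic to straight-line complexity, \emph{Comput. Complexity} 15 (2006), 252--262.

\bibitem{BCS97} P. B\"urgisser, M. Clausen and M. A. Shokrollahi, \emph{Algebraic Complexity Theory}, Springer, 1997.

\bibitem{CC88} D. V. Chudnovsky and G. V. Chudnovsky, Algebraic complexities and algebraic curves over finite fields, \emph{J. Complexity} 4 (1988), 285--316.

\bibitem{Fri16} S. Friedland, Remarks on the symmetric rank of symmetric tensors, \emph{SIAM J. Matrix Anal. Appl.} 37 (2016), 320--337.

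\bibitem{HM82} M. Hazewinkel and C. F. Martin, A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line, \emph{J. Pure Appl. Algebra} 25 (1982), 207--211.

\bibitem{Kam05} M. Kaminski, A lower bound on the complexity of polynomial multiplication over finite fields, \emph{SIAM J. Comput.} 34 (2005), 960--992.

\bibitem{KB89} M. Kaminski and N. H. Bshouty, Multiplicative complexity of polynomial multiplication over finite fields, \emph{J. ACM} 36 (1989), 150--170.

\bibitem{Lan14} J. M. Landsberg, New lower bounds for the rank of matrix multiplication, \emph{SIAM J. Comput.} 43 (2014), 144--149.

\bibitem{LO15} J. M. Landsberg and G. Ottaviani, New lower bounds for the border rank of matrix multiplication, \emph{Theory Comput.} 11 (2015), 285--298.

\bibitem{Li26} J. Li, Rank and border rank additivity of complex tensors with a Hankel summand, arXiv:2610.24982.

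\bibitem{NY19} J. Nie and K. Ye, Hankel tensor decompositions and ranks, \emph{SIAM J. Matrix Anal. Appl.} 40 (2019), 486--516.

\bibitem{Ran12} H. Randriambololona, Bilinear complexity of algebras and the Chudnovsky--Chudnovsky interpolation method, \emph{J. Complexity} 28 (2012), 489--517.

\bibitem{Ser83} J.-P. Serre, Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 296 (1983), 397--402.

\bibitem{STV92} I. E. Shparlinski, M. A. Tsfasman and S. G. Vladut, Curves with many points and multiplication in finite fields, \emph{Coding Theory and Algebraic Geometry}, Lecture Notes in Math. 1518, Springer, 1992, 145--169.

\bibitem{Str73} V. Strassen, Vermeidung von Divisionen, \emph{J. Reine Angew. Math.} 264 (1973), 184--202.

\bibitem{Str83} V. Strassen, Rank and optimal computation of generic tensors, \emph{Linear Algebra Appl.} 52/53 (1983), 645--685.

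\bibitem{Wan26} C. Wang, Automated lower bounds for bilinear complexity over finite fields, arXiv:2603.07280.

\bibitem{Win77} S. Winograd, Some bilinear forms whose multiplicative complexity depends on the field of constants, \emph{Math. Systems Theory} 10 (1977), 169--180.

\end{thebibliography}

\end{document}
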